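\documentclass[a4paper,11pt,DIV=14,parskip=half-,abstract=true]{scrartcl}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem{claim}{Claim}
\newtheorem{case}{Case}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\calA}{\mathcal A}
\newcommand{\emb}{\mathrm{emb}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Area}{Area}

\title{Minimal Two-Spheres of Least Area\\ Need Not Be Embedded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed three-manifold carries a Riemannian metric for which the minimal two-spheres of least area are not embedded. In fact, all embedded minimal two-spheres can be made larger than an immersed one by any prescribed factor. On the three-sphere, this happens for an open set of metrics with positive scalar curvature. This contrasts with the embeddedness theorems of Meeks--Yau for homotopically nontrivial spheres and of Song for minimal surfaces of unrestricted genus. The main tool is a maximum principle in long torus necks which needs no bound on the area, curvature or index of the surface to which it is applied.
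\end{abstract}

\section{Introduction}

A recurring principle in Riemannian geometry is that the smallest closed minimal hypersurface of a given kind has no self-intersections. Calabi--Cao~\cite{CC92} proved that a shortest closed geodesic on a two-sphere of nonnegative curvature is simple. In dimension three there are two fundamental results of this type, and neither needs a curvature assumption. Meeks--Yau~\cite{MY80} showed that a two-sphere of least area among the homotopically nontrivial ones is either embedded or a double cover of an embedded projective plane. Song~\cite{So18} showed that a closed minimal surface of least area among those of arbitrary topological type is embedded; see also the related work of Mazet--Rosenberg~\cite{MR17}.

Here we study the problem that lies between these two theorems, in which the topological type is fixed but the homotopy class is not. For a closed Riemannian three-manifold $(M,g)$, set
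\begin{align*}
\calA(M,g)&:=\inf\{\Area(F) : F\colon\Sph^2\to M \text{ is a nonconstant branched minimal immersion}\},\\
\calA_\emb(M,g)&:=\inf\{\Area(F) : F\colon\Sph^2\to M \text{ is a minimal embedding}\}.
\end{align*}
By the energy gap and compactness theorems of Sacks--Uhlenbeck~\cite{SU81}, the first infimum is positive and attained whenever it is finite. The question is whether a minimal two-sphere of least area must be embedded.

The case of most interest is $M=\Sph^3$, where the theorem of Meeks--Yau gives no information. Both numbers are then finite for every metric, the first by~\cite{SU81} and the second by the min-max theorem of Simon--Smith~\cite{Sm82}. In the absence of stable minimal spheres, the min-max sphere realises $\calA_\emb$, see Haslhofer--Ketover~\cite{HK19}, and Wang--Zhou~\cite{WZ26} recently found a second embedded minimal sphere for arbitrary metrics. These results do not compare the embedded spheres with the immersed ones, and to our knowledge it was not known whether $\calA=\calA_\emb$ on $\Sph^3$. We show that the two numbers are not even comparable.

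\begin{theo}\label{theo.sphere}
For every $\Lambda>1$ there is a smooth metric $g$ of positive scalar curvature on $\Sph^3$ with the following properties.
\begin{enumerate}
\item\label{item.imm} There are at least $\Lambda$ geometrically distinct immersed two-spheres which are totally geodesic, strictly stable, and of area less than $1$.
\item\label{item.emb} Every embedded minimal two-sphere has area greater than $\Lambda$.
\end{enumerate}
In particular, no minimal two-sphere of least area in $(\Sph^3,g)$ is embedded.
\end{theo}

\begin{rem}
Our examples contain an embedded minimal torus which is much smaller than the spheres in Point~\ref{item.imm}, so there is no conflict with Song's theorem. They show that his theorem fails if the competitors are restricted to genus zero. Likewise, the theorem of Meeks--Yau fails if ``homotopically nontrivial'' is replaced by ``strictly stable''.
\end{rem}

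If no curvature condition is imposed, the topology of the ambient manifold plays no role.

\begin{theo}\label{theo.all}
For every closed connected three-manifold $M$ and every $\Lambda>1$, there is a smooth metric on $M$ for which Points~\ref{item.imm} and~\ref{item.emb} of Theorem~\ref{theo.sphere} hold.
\end{theo}

The metrics we construct on $\Sph^3$ are invariant under a circle action, but the phenomenon does not depend on this symmetry.

\begin{cor}\label{cor.open}
For every $\Lambda>1$, the set of metrics of positive scalar curvature on $\Sph^3$ with $\calA_\emb>\Lambda\calA$ has nonempty interior in the smooth topology.
\end{cor}

\begin{rem}
The metrics of Theorem~\ref{theo.sphere} have nonnegative sectional curvature outside one thin solid torus. We do not know whether a minimal two-sphere of least area in $\Sph^3$ must be embedded when the Ricci curvature is positive everywhere.
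\end{rem}

Let us describe the idea of the proof and the contents of the sections. The examples contain a long neck $T^2\times I$ whose cross-sections first grow and then slowly shrink. A minimal annulus which enters the neck obliquely winds around it many times, turns, and comes back, crossing itself on the way. The point is to show that an embedded minimal sphere, which need not have any symmetry, cannot turn around.

This is done in Section~\ref{sec.neck}. The complement of the ball bounded by such a sphere is weakly mean convex, and so it contains a stable minimal disk running along the neck. In the universal cover of the neck, the lifts of this disk confine the sphere to slabs of bounded width that cross the tori at a definite angle. In such a slab the sphere cannot have a highest point.

In Section~\ref{sec.metric} we construct the metrics. We take the product of a long convex surface with a short circle and perform a surgery on one of the circles, keeping the scalar curvature positive. In Section~\ref{sec.immersed} we obtain the immersed spheres from geodesic loops on the convex surface, which turn around after a small fraction of the neck. Finally, in Section~\ref{sec.proofs} we show that every embedded minimal sphere runs through almost the whole neck, and deduce the results above.

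\section{A maximum principle in long torus necks}\label{sec.neck}

Throughout the article, $\varphi,\psi,\theta$ are coordinates on $\RR/2\pi\ZZ$. In this section we fix $\eps>0$, an open interval $I$, a compact interval $I_0\subset I$, and a smooth function $\beta\colon I\to(0,\infty)$ with $\beta''<0$.

\begin{defi}\label{def.neck}
For $L>0$, the \emph{neck} $N_L$ is the manifold $\{(r,\varphi,\theta): r/L\in I\}$ with the metric
\begin{equation}\label{eq.neck}
dr^2+\beta(r/L)^2\,d\varphi^2+\eps^2\,d\theta^2 .
\end{equation}
A \emph{wall} in $N_L$ is a properly embedded, two-sided, stable minimal surface without boundary. It need not be connected.
\end{defi}

\begin{theo}[Maximum principle]\label{theo.max}
The following holds for all sufficiently large $L$. Let $\Sigma\subset N_L$ be a properly embedded minimal surface on which $r$ attains its maximum $r_0$, with $r_0/L\in I_0$. Then $\Sigma$ intersects every wall that meets the torus $\{r=r_0\}$.
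\end{theo}

The proof rests on the fact that walls are nowhere almost tangent to the tori.

\begin{lemma}\label{lemma.wall}
There are $c_0,C_0>0$ such that for all sufficiently large $L$, every wall $D\subset N_L$ satisfies
\begin{equation*}
|A_D|\le C_0/L \qquad\text{and}\qquad |\nabla^D r|\ge c_0
\end{equation*}
at all points where $r/L$ is within distance $c_0$ of $I_0$.
\end{lemma}

\begin{rem}
Closely related transversality statements and maximum principles were used by Collin--Hauswirth--Mazet--Rosenberg~\cite{CHMR17} and Mazet--Rosenberg~\cite{MR20} to keep embedded minimal surfaces out of hyperbolic cusps and Margulis tubes. In Theorem~\ref{theo.max}, all the control comes from the wall. The idea of controlling a minimal surface by a stable one in its complement is also well established, and is central in the work of Colding--Minicozzi~\cite{CM04}.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{theo.max} (assuming Lemma~\ref{lemma.wall})]
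Suppose that there are $L_i\to\infty$, surfaces $\Sigma_i\subset N_{L_i}$ with maxima $r_i$ as in the statement, and walls $D_i$ which meet $\{r=r_i\}$ but not $\Sigma_i$. We may assume that $r_i/L_i\to u_\infty\in I_0$. On the universal cover of $N_{L_i}$ we use the coordinates
\begin{equation*}
(x_1,x_2,x_3)=\big(\beta(u_\infty)\varphi,\ \eps\theta,\ r-r_i\big),
\end{equation*}
translated horizontally so that the origin lies over a maximum point of $r$ on $\Sigma_i$. The lifted metrics converge smoothly on compact sets to the Euclidean metric, and the deck group is a fixed lattice $\Gamma$ in the $(x_1,x_2)$-plane. Let $\widehat\Sigma_i$ and $\widehat D_i$ be the full preimages of the two surfaces. Then $0\in\widehat\Sigma_i\subset\{x_3\le0\}$.

Since $D_i$ meets $\{r=r_i\}$, the surface $\widehat D_i$ contains a point at bounded distance from the origin. By Lemma~\ref{lemma.wall}, after passing to a subsequence, larger and larger intrinsic disks around these points converge smoothly to a plane $\Pi$ which is not horizontal. Choose orthonormal linear coordinates $(n,s,t)$ such that $n$ is constant on $\Pi$ and
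\begin{equation*}
x_3=c_1s+c_2n,\qquad c_1>0,\quad |c_2|\le1 .
\end{equation*}
As $\Pi$ is not horizontal, $n$ does not vanish identically on $\Gamma$. Hence among the $\Gamma$-translates of $\Pi$ there are planes $\{n=d_-\}$ and $\{n=d_+\}$ with $d_-<0<d_+$. Set
\begin{equation*}
d=1+\max|d_\pm|,\qquad s_0=(d+1)/c_1,\qquad t_0=2(d+s_0).
\end{equation*}
For large $i$, the $\Gamma$-invariant surface $\widehat D_i$ contains two graphs $n=h_\pm(s,t)$ over the rectangle $\{|s|\le s_0,\ |t|\le t_0\}$, with $-d<h_-<0<h_+<d$. Let $Q_i$ be the compact region between these graphs, and consider the function
\begin{equation*}
\Phi=x_3+t_0^{-2}\,(2n^2+2s^2-t^2)
\end{equation*}
on the compact set $\widehat\Sigma_i\cap Q_i$.

This set contains the origin, where $\Phi=0$. It misses the two graphs by assumption. It also misses the face $\{s=s_0\}$, on which $x_3\ge1$. On the face $\{s=-s_0\}$ we have $x_3\le-1$, and so $\Phi<0$ because $2d^2+2s_0^2<t_0^2$. At its points on the faces $\{|t|=t_0\}$, the same inequality and $x_3\le0$ give $\Phi<0$ again. Thus $\Phi|_{\widehat\Sigma_i}$ has a local maximum in the interior of $Q_i$.

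On the other hand, the Euclidean Hessian of $\Phi$ has eigenvalues $4t_0^{-2},4t_0^{-2},-2t_0^{-2}$, so its trace over any two-plane is at least $2t_0^{-2}$. The regions $Q_i$ lie in a fixed compact set, on which the metrics converge in $C^1$. Since $\widehat\Sigma_i$ is minimal, it follows that $\Delta_{\widehat\Sigma_i}\Phi>0$ in $Q_i$ for large $i$. This is a contradiction.
\end{proof}

For the lemma we need two standard facts about two-sided stable minimal surfaces. First, stability passes to covering spaces, since it is characterised by the existence of a positive supersolution of the Jacobi equation~\cite{FCS80}. Second, Schoen's estimate~\cite{Sc83} says that at a point of intrinsic distance at least $\varrho$ from the boundary, the second fundamental form is bounded in terms of $\varrho$ and of bounds for the ambient curvature tensor and its first derivative.

\begin{proof}[Proof of Lemma~\ref{lemma.wall}]
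Fix a compact interval $I_1$ containing $I_0$ in its interior, and an open interval $I_2\supset I_1$ with compact closure in $I$. We pass to the universal cover of $N_L$ and divide lengths by $L$. In the coordinates $u=r/L$ and $z=(\varphi/L,\eps\theta/L)$, the result is $I\times\RR^2$ with the metric
\begin{equation*}
du^2+\beta(u)^2\,dz_1^2+dz_2^2 .
\end{equation*}
This metric is independent of $L$, and all translations in $z$ are isometries. The deck group is the lattice $\Gamma_L=\frac{2\pi}{L}(\ZZ\times\eps\ZZ)$. The preimage $\widehat D$ of a wall is embedded, stable and $\Gamma_L$-invariant. By Schoen's estimate, its curvature is uniformly bounded in $I_2\times\RR^2$. Scaling back gives the first inequality.

For the second, suppose that there are $L_i\to\infty$, walls $D_i$, and points $x_i\in\widehat D_i\cap(I_1\times\RR^2)$ at which $|\nabla^{\widehat D_i}u|\to0$. After translating in $z$, we may assume that $x_i\to(u_\infty,0)$. By the curvature bound, a subsequence of the pointed surfaces $(\widehat D_i\cap(I_2\times\RR^2),x_i)$ converges smoothly to a connected, stable, immersed minimal surface $D_\infty$. Along every divergent path of finite length in $D_\infty$, the function $u$ tends to an end point of $I_2$.

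\begin{claim}\label{claim.flat}
Near its base point, $D_\infty$ is contained in the plane $\{u=u_\infty\}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim.flat}]
For some $\delta>0$, neighbourhoods of $x_i$ in $\widehat D_i$ are graphs $u=w_i(z)$ over $B_{2\delta}\subset\RR^2$, with $w_i\to w$ smoothly and $\nabla w(0)=0$. Let $v\in\Gamma_{L_i}$ with $|v|<\delta$. The graphs of $w_i$ and $w_i(\cdot+v)$ over $B_\delta$ both lie in the embedded surface $\widehat D_i$. Hence the set where these functions agree is open and closed, and their difference does not change sign in $B_\delta$.

The lattices $\Gamma_{L_i}$ become dense, so $w(\cdot+v)-w$ does not change sign in $B_\delta$ for any $v\in\RR^2$ with $|v|<\delta$. Taking difference quotients, we see that no directional derivative $\partial_ew$ changes sign there. The minimal graph equation is invariant under translations in $z$, so $\partial_ew$ solves a homogeneous linear elliptic equation. As it vanishes at the origin, it vanishes identically by the strong maximum principle. Thus $w$ is constant on $B_\delta$.
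\end{proof}

By the claim, the plane $\{u=u_\infty\}$ is minimal. Hence $\beta'(u_\infty)=0$ and the plane is totally geodesic. By unique continuation it contains all of $D_\infty$. So $D_\infty$ is complete, and is therefore the whole plane. Its stability means that
\begin{equation*}
\int|\nabla\zeta|^2\ \ge\ \int\Ric(\partial_u,\partial_u)\,\zeta^2\ =\ -\frac{\beta''(u_\infty)}{\beta(u_\infty)}\int\zeta^2
\end{equation*}
for all compactly supported functions $\zeta$ on a flat plane. This is impossible because $\beta''<0$.
\end{proof}

\section{Surgery on a thin product}\label{sec.metric}

We first construct the solid torus to be glued in. It is a simple version of the torpedo metrics of Gromov--Lawson~\cite{GL80}. The surgery has codimension two, and positive scalar curvature can be kept because we are free to choose the circle as short as we like.

\begin{lemma}\label{lemma.glue}
Let $0<\tau<1/10$. There are $\eps\in(0,\tau)$ and smooth functions $c>0$ and $0\le f\le\eps$ on $[\tau/2,\tau]$ such that
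\begin{equation}\label{eq.V}
d\rho^2+c(\rho)^2\,d\psi^2+f(\rho)^2\,d\theta^2
\end{equation}
is a smooth metric on a solid torus $V$ with core $\{\rho=\tau/2\}$ and with the $\theta$-circles as meridians, and such that:
\begin{enumerate}
\item the scalar curvature is positive;
\item $(cf)'>0$;
\item $c=\sin\rho$ and $f=\eps$ near $\rho=\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scalar curvature $R$ of \eqref{eq.V} is given by
\begin{equation*}
\frac R2=-\frac{c''}{c}-\frac{f''}{f}-\frac{c'f'}{cf}=-\frac{c''}{c}-\frac{(cf')'}{cf}.
\end{equation*}
Write $t=\rho-\tau/2$. Fix a smooth nondecreasing function $\chi\ge0$ on $[0,\infty)$ which is constant near $0$ and satisfies $\chi(x)=x$ for $x\ge1$. For small $\delta\in(0,\tau/4)$, set
\begin{equation*}
c=\sin\big(\tau/2+\delta\chi(t/\delta)\big).
\end{equation*}
Then $c\ge\sin(\tau/2)$, $0\le c'\le C$ and $|c''|\le C/\delta$, with $C$ independent of $\delta$. Moreover, $c=\sin\rho$ for $t\ge\delta$.

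For $0\le t\le\delta$ let $f=\delta\sin(t/\delta)$. The metric then closes up smoothly at $t=0$. On the support of $c'$ we have $0<f'/f\le1/t\le C/\delta$, so that $R/2\ge\delta^{-2}-C(\tau)\delta^{-1}>0$ in this range if $\delta$ is small.

At $t=\delta$ we have $cf'>0$ and $(cf')'=c'\cos1-c\,\delta^{-1}\sin1<0$, again for small $\delta$. We can therefore continue $cf'$ to a smooth nonincreasing function on $\{t\geq\delta\}$ which vanishes for $t\ge2\delta$, and define $f$ by integration. For $t\ge\delta$ this gives $R/2\ge1$ and $0\le f'\le1$. For $t\ge2\delta$, the function $f$ is a constant $\eps\le2\delta$. Finally, $(cf)'>0$ because $c',f'\ge0$, with $f'>0$ for $t\le\delta$ and $c'>0$ for $t\ge\delta$.
\end{proof}

Next we fix the profile of the neck. Let
\begin{equation*}
q(u)=2-2e^{-u}-u,\qquad u\ge0 .
\end{equation*}
Then $q(0)=0$, $q''<0$ and $-u\le q(u)<1$, and $q$ attains its maximum at $u=\log2$. For $j>0$, let $u(j)>\log2$ be the solution of $q(u)=-j$, and set
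\begin{equation*}
P(j)=\int_0^{u(j)}\frac{du}{\sqrt{q(u)+j}} .
\end{equation*}
Since $q'(u(j))<0$, the substitution $u=u(j)(1-v^2)$ shows that $P$ is smooth. Since $u(j)\ge j$, we have $P(j)\ge j/\sqrt{1+j}$. We can thus fix, once and for all, a number $j_*>1$ such that
\begin{equation}\label{eq.jstar}
P(j_*)>2P(1),\qquad\text{and we write}\qquad P_*=\max_{[1,j_*]}P .
\end{equation}

The construction has four parameters, chosen in the following order.
\begin{enumerate}
\item Let $\sigma>0$ be so small that $U:=1/(8\sigma)\ge u(j_*)+6$, and set
\begin{equation*}
\beta(u)=\sqrt{\tfrac14+\sigma q(u)},\qquad 0\le u\le U+1 .
\end{equation*}
Then $\sigma j_*\le\frac18$, $\frac{3}{10}<\beta<\frac35$ and $\beta''<0$.
\item Let $\tau\in(0,1/10)$ be so small that
\begin{equation}\label{eq.tau}
\sin^2(\pi/6-3\tau)\ge\tfrac14-\tfrac\sigma2 .
\end{equation}
\item Let $\eps$ and $V$ be given by Lemma~\ref{lemma.glue}.
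\item Let $L$ be large, depending on all previous choices.
\end{enumerate}

Put $\ell=L(U+1)+\arcsin\beta(U+1)$. Consider the continuous function on $[-\pi/6,\ell]$ which equals $\sin(r+\pi/6)$ for $r\le0$, equals $\beta(r/L)$ for $0\le r\le L(U+1)$, and equals $\sin(\ell-r)$ afterwards. Each piece has negative second derivative in its interior. For large $L$, the first derivative jumps downwards at both corners. Rounding the corners within distance $\tau$, we obtain a smooth function $b$ with $b''<0$ on $(-\pi/6,\ell)$. Hence
\begin{equation*}
h=dr^2+b(r)^2\,d\varphi^2
\end{equation*}
is a smooth metric of positive curvature on $\Sph^2$. Note that $b'>0$ for $r<L\log2$.

Let $p\in\Sph^2$ be the point with $r=-3\tau$ and $\varphi=0$. It lies near the rim of the round convex cap $\{r\le-\tau\}$, and $B_\tau(p)\subset\{r\le-2\tau\}$. We denote by $(\rho,\psi)$ the geodesic polar coordinates about $p$. On the cap we have $\rho<\pi/3$ and $h=d\rho^2+\sin^2\!\rho\,d\psi^2$.

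\begin{defi}\label{def.M}
Let $(M_L,g_L)$ be obtained from $(\Sph^2\times\Sph^1,\,h+\eps^2d\theta^2)$ by removing $B_\tau(p)\times\Sph^1$ and gluing in $V$, matching the coordinates $(\rho,\psi,\theta)$. We denote by $W\subset M_L$ the union of $V$ with the remaining part of $\{r\le LU\}$.
\end{defi}

By Lemma~\ref{lemma.glue}, the metric $g_L$ is smooth and has positive scalar curvature. The domain $W$ is obtained from $V$ by adding a collar, so it is a solid torus whose meridians are the $\theta$-circles. Its complement is a solid torus whose meridians are the $\varphi$-circles. Thus $M_L$ is diffeomorphic to $\Sph^3$. On $\{\tau\le r\le LU\}$, the metric has the form \eqref{eq.neck}.

\section{Immersed spheres from geodesic loops}\label{sec.immersed}

\begin{prop}\label{prop.immersed}
For large $L$, the solid torus $W$ contains immersed two-spheres which are totally geodesic, strictly stable, and of area less than
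\begin{equation*}
a_L:=5\pi P_*\,\eps L\,\sigma^{-1/2}.
\end{equation*}
The number of geometrically distinct such spheres tends to infinity with $L$.
\end{prop}

\begin{proof}
For $j\in[1,j_*]$, let $J=\sqrt{1/4-\sigma j}$. By \eqref{eq.tau} and the monotonicity of $b$, we have
\begin{equation}\label{eq.head}
b^2-J^2\ge\sigma/2\qquad\text{on }[-3\tau,\tau].
\end{equation}
Let $\gamma_j$ be the unit speed geodesic of $(\Sph^2,h)$ which leaves $p$ in the direction of increasing $r$ with Clairaut constant $J$. Then
\begin{equation*}
\dot r=\frac{\sqrt{b^2-J^2}}{b},\qquad \dot\varphi=\frac{J}{b^2}
\end{equation*}
up to the first time $s_1$ at which $b=J$. In the neck, $b^2-J^2=\sigma(q(r/L)+j)$, so this turning point lies at $r=Lu(j)$. The total change of $\varphi$ on $[0,s_1]$ is
\begin{equation*}
\Theta_L(j)=\int_{-3\tau}^{Lu(j)}\frac{J\,dr}{b\sqrt{b^2-J^2}}=L\sigma^{-1/2}\,\vartheta(j)+E_L(j),
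\qquad
\vartheta(j):=\int_0^{u(j)}\frac{J}{\beta}\,\frac{du}{\sqrt{q+j}} .
\end{equation*}
The function $\vartheta$ is smooth, for the same reason as $P$, and is independent of $L$. The term $E_L$ only involves integrals over subintervals of $[-3\tau,\tau]$. By \eqref{eq.head}, it is bounded in $C^1([1,j_*])$ independently of $L$.

On the range of integration in $\vartheta$ we have $\frac12<J/\beta\le1$. Thus \eqref{eq.jstar} gives
\begin{equation*}
\vartheta(j_*)>\tfrac12P(j_*)>P(1)\ge\vartheta(1),
\end{equation*}
and so $\vartheta'$ has a positive lower bound on some subinterval of $(1,j_*)$. It follows that the number of parameters $j$ satisfying
\begin{equation}\label{eq.good}
\Theta_L(j)\in\pi\ZZ\qquad\text{and}\qquad\Theta_L'(j)>0
\end{equation}
tends to infinity with $L$.

Fix such a $j$ and write $\gamma=\gamma_j$. The isometry $\varphi\mapsto-\varphi$ fixes $p$ and $\gamma(s_1)$, and it reverses $\dot\gamma(s_1)$. Hence $\gamma|_{[0,2s_1]}$ is a geodesic loop at $p$ whose two halves are exchanged by this isometry. On the first half, $\rho(\gamma(s))=s$ as long as $\gamma$ stays in the round cap, and $r>-\tau$ afterwards. So the loop meets $B_\tau(p)$ only in two radial segments, one at each end.

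We close up the cylinder $\gamma|_{[\tau,2s_1-\tau]}\times\Sph^1$ with the two corresponding meridian disks $\{\psi=\text{const}\}$ of $V$. The result is a smoothly immersed sphere $S_j\subset W$. It is totally geodesic, since the cylinder is the product of a geodesic with a circle and each disk is fixed by a reflection in $\psi$. Different values of $j$ give different spheres, as the maximum of $r$ on $S_j$ is $Lu(j)$. Using $f\le\eps$, $b\le1$ and \eqref{eq.head}, we find
\begin{equation*}
\Area(S_j)\le4\pi\eps s_1=4\pi\eps\int_{-3\tau}^{Lu(j)}\frac{b\,dr}{\sqrt{b^2-J^2}}
\le4\pi\eps\Big(4\tau\sqrt{2/\sigma}+L\sigma^{-1/2}P_*\Big)<a_L
\end{equation*}
for large $L$.

It remains to prove stability. Let $K$ be the Gauss curvature of $h$, and let $y$ solve $y''+Ky=0$ along $\gamma$ with $y(0)=0$ and $y'(0)=1$.

\begin{claim}\label{claim.jacobi}
We have $y>0$ on $(0,s_1]$ and $y'(s_1)>0$.
\end{claim}

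\begin{proof}[Proof of Claim~\ref{claim.jacobi}]
Let $e_r=\partial_r$ and $e_\varphi=b^{-1}\partial_\varphi$. Let $\nu=\dot r\,e_\varphi-b\dot\varphi\,e_r$, a unit normal of $\gamma$. The function $k=\langle\partial_\varphi,\nu\rangle=b\dot r$ is the normal component of a Killing field, so it solves the same equation as $y$. It is positive on $[0,s_1)$ and has a simple zero at $s_1$. The Wronskian identity $ky'-k'y=k(0)>0$ shows that $y/k$ is increasing on $[0,s_1)$, and that $y(s_1)=-k(0)/k'(s_1)>0$. This proves the first assertion.

For the second, we parametrise the geodesics from $p$ by their initial angle $\alpha$ with $e_r$. Then $J=b(-3\tau)\sin\alpha$, so $dj/d\alpha<0$, and the variation field is $y\nu$. At the turning point $\dot\gamma=e_\varphi$ and $\nu=-e_r$. As $\alpha$ varies, this point therefore moves with velocity
\begin{equation*}
-y(s_1)\,e_r+b\,\frac{d\Theta_L}{d\alpha}\,e_\varphi .
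\end{equation*}
We differentiate the identity $\dot\gamma=e_\varphi$ covariantly along the curve of turning points. On the left we obtain $y'(s_1)\nu$, since $\gamma$ is a geodesic. On the right we use $\nabla_{e_r}e_\varphi=0$ and $\nabla_{e_\varphi}e_\varphi=-(b'/b)e_r$. This yields
\begin{equation*}
y'(s_1)=b'\big(Lu(j)\big)\,\Theta_L'(j)\,\frac{dj}{d\alpha}.
\end{equation*}
The first factor is negative because $u(j)>\log2$, the second is positive by \eqref{eq.good}, and the third is negative.
\end{proof}

The circle $\{\gamma(s_1)\}\times\Sph^1$ divides $S_j$ into two isometric disks. Let $S^+$ be the one corresponding to $s\le s_1$. On its cylindrical part, $y$ is a Jacobi function. On its meridian disk, $c$ is a Jacobi function, being the normal component of the Killing field $\partial_\psi$. Both equal $\sin\rho$ near $\rho=\tau$. They thus combine to a smooth positive function on $S^+$, still denoted by $y$, with $\Delta y+\Ric(\nu,\nu)y=0$. For any smooth function $\zeta$, integration by parts gives
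\begin{equation*}
\int_{S^+}|\nabla\zeta|^2-\Ric(\nu,\nu)\zeta^2
=\int_{S^+}y^2\,\big|\nabla(\zeta/y)\big|^2+\frac{y'(s_1)}{y(s_1)}\int_{\partial S^+}\zeta^2 .
\end{equation*}
By Claim~\ref{claim.jacobi}, this is positive unless $\zeta$ vanishes on $S^+$. The same holds on the other disk, so $S_j$ is strictly stable.
\end{proof}

\section{Proofs of the main results}\label{sec.proofs}

We begin by locating the minimal spheres. The following observation will force them to meet the core of $V$.

\begin{lemma}\label{lemma.core}
Let $(B,g_B)$ be a connected noncompact surface and let $f>0$ be a smooth function on $B$. Then $(B\times\Sph^1,\,g_B+f^2d\theta^2)$ contains no immersed minimal two-sphere.
\end{lemma}

\begin{proof}
On such a sphere $\Sigma$, the angle $\theta$ lifts to a real-valued function. The vector field $\partial_\theta=f^2\nabla\theta$ is Killing and $\Sigma$ is minimal, so $\operatorname{div}_\Sigma(f^2\nabla^\Sigma\theta)=0$. Multiplying by $\theta$ and integrating shows that $\theta$ is constant. Thus $\Sigma$ is a closed surface immersed in $B$, which is impossible.
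\end{proof}

\begin{prop}\label{prop.embedded}
The following holds for all sufficiently large $L$. Suppose that $W$ is isometrically embedded in a closed Riemannian three-manifold, and let $\Sigma$ be an embedded minimal two-sphere in this manifold which meets $V$. Then $\Sigma$ meets the torus $\{r=L(U-1)\}$, and
\begin{equation*}
\Area(\Sigma)\ge\eps LU .
\end{equation*}
\end{prop}

\begin{proof}
Suppose that $\Sigma$ misses this torus. Being connected, it then lies in the part of $W$ that the torus encloses. We rule out three cases in turn.

\begin{case}
$\Sigma$ is contained in $V\cup\{r\le-2\tau\}$.
\end{case}

In a neighbourhood of this region the metric has the form \eqref{eq.V}, where $c=\sin\rho$ and $f=\eps$ for $\tau\le\rho<\pi/3$. A maximum point of $\rho$ on $\Sigma$ does not lie on the core, and $\Sigma$ is tangent there to a level set of $\rho$. By minimality, $\Delta_\Sigma\rho=(cf)'/(cf)>0$ at this point, a contradiction.

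\begin{case}
The maximum of $r$ on $\Sigma\setminus V$ lies in $(-2\tau,L\log2)$.
\end{case}

In the same way, $\Delta_\Sigma r=b'/b>0$ at a maximum point, which is impossible.

\begin{case}
The maximum of $r$ on $\Sigma\setminus V$ lies in $[L\log2,L(U-1))$.
\end{case}

We use the following theorem of Meeks--Yau~\cite{MY82}. Let $N$ be a compact Riemannian three-manifold whose boundary has nonnegative mean curvature. Then every smooth simple closed curve in $\partial N$ which is null-homotopic in $N$ bounds a disk of least area in $N$. This disk is smoothly embedded, and it either lies in $\partial N$ or meets $\partial N$ only along the curve.

A solid torus is irreducible, so $\Sigma$ bounds a ball in $W$. Let $N$ be obtained from $W$ by removing the interior of this ball. We change the metric in $\{r>L(U-\frac12)\}$ by replacing $\beta$ with a positive function whose derivative at $U$ is positive. Then $\partial W$ is mean convex and the other boundary component $\Sigma$ is minimal. Removing a ball does not change the fundamental group, so a meridian of $\partial W$ is null-homotopic in $N$. It is essential in $\partial N$, and it therefore bounds a properly embedded least area disk $D\subset N$, which is disjoint from $\Sigma$.

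The disk $D$ meets every torus $\{r=r_0\}$ with $0<r_0<LU$. Otherwise it would lie in the collar $\{r>r_0\}$ of $\partial W$, in which the meridian is not null-homotopic. Now let $I=(\frac12,U-\frac12)$ and $I_0=[\log2,U-1]$. Then $D\cap N_L$ is a wall which meets every level torus and is disjoint from $\Sigma\cap N_L$. For large $L$, this contradicts Theorem~\ref{theo.max}.

This proves the first assertion. By connectedness, $\Sigma$ meets all the tori $\{r=r_0\}$ with $L\le r_0\le L(U-1)$. We can thus find at least $L(U-2)/(2\eps)$ disjoint open balls of radius $\eps$ with centres on $\Sigma$ in this range. As $L\to\infty$, these balls converge uniformly and smoothly to Euclidean balls, since the two circles generating each torus have length at least $2\pi\eps$. By the monotonicity formula, for large $L$ each ball contains a portion of $\Sigma$ of area at least $3\eps^2$. Since $U\ge6$, we conclude that
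\begin{equation*}
\Area(\Sigma)\ge\tfrac32\,\eps L(U-2)\ge\eps LU .\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.sphere}]
The ratio of the bounds in Propositions~\ref{prop.embedded} and~\ref{prop.immersed} is
\begin{equation*}
\frac{\eps LU}{a_L}=\frac{1}{40\pi P_*\sqrt\sigma},
\end{equation*}
where $P_*$ is an absolute constant. We choose $\sigma$ so small that this ratio exceeds $\Lambda$. We then fix $\tau$ and $\eps$ as in Section~\ref{sec.metric}, and take $L$ so large that both propositions apply and Proposition~\ref{prop.immersed} provides at least $\Lambda$ spheres.

The complement of the core of $V$ in $M_L$ is a warped product as in Lemma~\ref{lemma.core}, with $B$ an open disk. Hence every embedded minimal two-sphere in $M_L$ meets $V$, and by Proposition~\ref{prop.embedded} its area is greater than $\Lambda a_L$. The metric $g=a_L^{-1}g_L$ on $M_L\cong\Sph^3$ has all the required properties.
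\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.all}]
We keep the parameters of the previous proof. Embedding a solid torus in a ball in $M$, we write
\begin{equation*}
M=W\cup(T^2\times[0,1])\cup X,
\end{equation*}
where $X$ is compact with torus boundary. Fix a metric $g_X$ on $X$ which equals $dt^2+d\varphi^2+d\theta^2$ on a collar $\{0\le t\le2\}$ of $\partial X$, and let $X'=X\setminus\{t<1\}$. We equip $W$ with $g_L$ and $X$ with $\lambda^2g_X$. Across $T^2\times[0,1]$ we join the two by a smooth metric of the form $dt^2+b_1(t)^2d\varphi^2+b_2(t)^2d\theta^2$.

By the monotonicity formula, a closed minimal surface which meets $X'$ has area at least $c_X\lambda^2$, where $c_X>0$ depends only on $g_X$. We choose $\lambda$ so that $c_X\lambda^2>\Lambda a_L$. The open solid torus $M\setminus X'$ with its core removed is a warped product as in Lemma~\ref{lemma.core}. Hence an embedded minimal two-sphere which misses $X'$ meets $V$, and by Proposition~\ref{prop.embedded} it also has area greater than $\Lambda a_L$. The spheres of Proposition~\ref{prop.immersed} lie in $W$ and are unaffected. Dividing the metric by $a_L$ completes the proof.
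\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.open}]
Let $g$ be the metric of Theorem~\ref{theo.sphere}. All nearby metrics have positive scalar curvature. A strictly stable minimal immersion has invertible Jacobi operator, so it persists under small changes of the metric by the implicit function theorem. Hence $\calA<1$ in a neighbourhood of $g$, and it suffices to show that $\calA_\emb\ge\Lambda$ in a neighbourhood of $g$.

Suppose not. Then there are metrics $g_i\to g$ and embedded $g_i$-minimal two-spheres $\Sigma_i$ of area less than $\Lambda$. We apply the compactness theorem for embedded minimal surfaces of bounded area and genus~\cite{CS85,Wh87}. It gives a subsequence which converges to a nonempty closed embedded $g$-minimal surface $\Sigma$ of area at most $\Lambda$, smoothly and with finite multiplicity away from finitely many points.

A closed embedded surface in $\Sph^3$ is two-sided, so the sheets of $\Sigma_i$ over $\Sigma$ are ordered. Thus $\Sigma$ with finitely many small disks removed embeds in $\Sigma_i\cong\Sph^2$. Each component of $\Sigma$ is therefore a sphere, contradicting Point~\ref{item.emb} of Theorem~\ref{theo.sphere}.
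\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{CC92} E.~Calabi and J.~Cao, \emph{Simple closed geodesics on convex surfaces}, J. Differential Geom. 36 (1992), 517--549.

\bibitem{CM04} T.~H.~Colding and W.~P.~Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold I: Estimates off the axis for disks}, Ann. of Math. 160 (2004), 27--68.

\bibitem{CHMR17} P.~Collin, L.~Hauswirth, L.~Mazet and H.~Rosenberg, \emph{Minimal surfaces in finite volume noncompact hyperbolic 3-manifolds}, Trans. Amer. Math. Soc. 369 (2017), 4293--4309.

\bibitem{CS85} H.~I.~Choi and R.~Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985), 387--394.

\bibitem{FCS80} D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. 33 (1980), 199--211.

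\bibitem{GL80} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem{HK19} R.~Haslhofer and D.~Ketover, \emph{Minimal 2-spheres in 3-spheres}, Duke Math. J. 168 (2019), 1929--1975.

\bibitem{MR17} L.~Mazet and H.~Rosenberg, \emph{Minimal hypersurfaces of least area}, J. Differential Geom. 106 (2017), 283--316.

\bibitem{MR20} L.~Mazet and H.~Rosenberg, \emph{Minimal surfaces near short geodesics in hyperbolic 3-manifolds}, Adv. Math. 372 (2020), 107285.

\bibitem{MY80} W.~H.~Meeks III and S.-T.~Yau, \emph{Topology of three-dimensional manifolds and the embedding problems in minimal surface theory}, Ann. of Math. 112 (1980), 441--484.

\bibitem{MY82} W.~H.~Meeks III and S.-T.~Yau, \emph{The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. 179 (1982), 151--168.

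\bibitem{SU81} J.~Sacks and K.~Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981), 1--24.

\bibitem{Sc83} R.~Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, in: Seminar on Minimal Submanifolds, Ann. of Math. Stud. 103, Princeton Univ. Press, 1983, 111--126.

\bibitem{Sm82} F.~R.~Smith, \emph{On the existence of embedded minimal 2-spheres in the 3-sphere, endowed with an arbitrary Riemannian metric}, PhD thesis (supervised by L.~Simon), University of Melbourne, 1982.

\bibitem{So18} A.~Song, \emph{Embeddedness of least area minimal hypersurfaces}, J. Differential Geom. 110 (2018), 345--377.

\bibitem{WZ26} Z.~Wang and X.~Zhou, \emph{Existence of two embedded minimal spheres in $S^3$ with an arbitrary metric}, preprint, arXiv:2607.08631.

\bibitem{Wh87} B.~White, \emph{Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. 88 (1987), 243--256.

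\end{thebibliography}

\end{document}
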